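# Finding cliques with few queries, and a new lower bound for online Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest clique that can be found in $G(n,1/2)$ with $n^\delta$ adaptive edge queries, for $1\le\delta\le2$, has size $(1+\delta/2)\log_2 n+O(\log\log n)$. This answers a question of Feige, Gamarnik, Neeman, Rácz and Tetali. The same argument proves the conjecture of Conlon, Fox, Grinshpun and He that the online Ramsey number of $K_k$ against a random Painter is $2^{(2/3+o(1))k}$. We then give a Painter who does exponentially better than random. This raises the lower bound on the diagonal online Ramsey number from $2^{(2-\sqrt2)k-O(1)}$ to $2^{0.7k}$.

## 1. Introduction

Throughout, $\log$ is to base 2.

### 1.1 The problems and the best previous results

**Finding cliques with queries.** An algorithm with unlimited computing power adaptively asks whether pairs of vertices are edges of $G(n,1/2)$. For $1\le\delta\le 2$, let $\alpha_\star(\delta)$ be the supremum of those $\alpha$ for which $n^\delta$ queries suffice, for all large $n$, to output a clique of size $\alpha\log n$ with probability at least $1/2$.

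Feige, Gamarnik, Neeman, Rácz and Tetali [6] showed that $\alpha_\star(\delta)\ge1+\delta/2$ and asked whether any algorithm does better. The best upper bound I know of is due to Alweiss, Ben Hamida, He and Moreira [1]:
$$\alpha_\star(\delta)\le 1+\sqrt{1-(2-\delta)^2/2}.$$
For $\delta=1$ these results give $1.5\le\alpha_\star(1)\le1.708$. Better bounds are known when the queries come in boundedly many rounds [4, 5]. Even for three rounds, the best bound at $\delta=1$ was $1+1/\sqrt3\approx1.577$, due to Csóka and Pongrácz [4].

**Online Ramsey numbers.** In each round, Builder draws a new edge on an infinite vertex set and Painter colours it red or blue. The online Ramsey number $\tilde r(m,t)$ is the least number of rounds in which Builder can force a red $K_m$ or a blue $K_t$. Conlon, Fox, Grinshpun and He [3] proved
$$\tilde r(k,k)\ge2^{(2-\sqrt2)k-O(1)},\qquad 2-\sqrt2\approx0.586.$$
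This was still recorded as the best lower bound in September 2026 [10].

Their Painter colours edges red independently with probability $p$. Let $\tilde r_{\rm rand}(m,t)$ be the number of rounds Builder needs to win with probability at least $1/2$ against such a Painter, maximised over $p$. Conjecture 7 of [3] states that
$$\tilde r_{\rm rand}(k,k)=2^{(2/3+o(1))k},\qquad \tilde r_{\rm rand}(m,t)=t^{(2/3+o(1))m}.$$
In the second statement $m$ is fixed, $t\to\infty$, and the $o(1)$ is understood to vanish as $m$ grows.

Finally, let $f(K_k,p)$ be the number of queries needed to expose a $k$-clique in $G(\infty,p)$ with probability at least $1/2$. A clique is *exposed* when all its pairs have been queried. As $p\to0$, the exponent of $1/p$ in $f(K_k,p)$ was known to lie between $(2-\sqrt2)k-O(1)$ and $2k/3$ [3].

### 1.2 New results

**Theorem 1.** Let $0<p<1$, and let $k\ge20$, $n\ge2$ and $Q\ge1$ be integers. Put
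$$\ell=\max\{k,\lceil\log n\rceil\},\qquad \Delta=p^k\,n\sqrt{2Q}.$$
Every adaptive randomised algorithm making at most $Q$ queries to $G(n,p)$ exposes a $k$-clique with probability at most
$$2^{1-\ell^2}+\bigl(200\,\ell^4p^{-3}\Delta^{1/20}\bigr)^k .$$

**Corollary 2.**

(a) Fix $1\le\delta\le2$. The largest clique that can be output with probability at least $1/2$ after $n^\delta$ queries to $G(n,1/2)$ has size $(1+\delta/2)\log n+O(\log\log n)$. In particular, $\alpha_\star(\delta)=1+\delta/2$.

(b) There is an absolute constant $C$ such that, for all $k\ge2$ and $0<p<1$,
$$(p/k)^{100}\,p^{-2k/3}\le f(K_k,p)\le Ck^4p^{-2k/3}.$$

(c) $\tilde r_{\rm rand}(k,k)=2^{2k/3+O(\log k)}$.

(d) For fixed $m\ge3$ and large $t$, $\tilde r_{\rm rand}(m,t)=t^{2m/3+O(1)}$, with an absolute implied constant.

Part (a) answers the question of [6]. Three rounds suffice to reach $1+\delta/2$ [6], so it also settles the problem for every fixed number of rounds from three upwards. Parts (c) and (d) prove Conjecture 7 of [3].

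By (c), independent random colouring cannot give an exponent above $2/3$. An adaptive Painter can.

**Theorem 3.** For all sufficiently large $k$, $\ \tilde r(k,k)>2^{0.7k}$.

The constant $0.7$ has not been optimised.

### 1.3 Method and credit

The starting point is the barrier for online discrepancy algorithms of Gamarnik, Kızıldağ, Perkins and Xu [7]. They freeze an algorithm shortly before it finishes and resample the rest of the input. A successful algorithm then produces many solutions with a common prefix. They exclude this configuration by a first moment calculation over tuples of growing length.

We freeze a query algorithm while a constant fraction of the pairs of its eventual clique are still unqueried. Three changes to the argument are needed.

1. We resample inside a fixed, denser random graph. All possible completions are then cliques of that one graph, and success requires many of them.
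2. A query algorithm never commits to a prefix. We instead extract a common kernel from the completions, outside which they are spread.
3. The completions lie mostly in a small vertex set chosen by the algorithm. We therefore need a first moment bound that holds for all small sets and all spread families at once. This is Lemma 6, whose proof contains the calculation over long tuples.

A union bound over partly queried sets already appears in [6], and we use one in place of the Jensen step of [7]. Kernel extraction is standard in work on sunflowers [2]. Lemma 6 draws on the high-moment method for upper tails [8] and on the deletion method [9]. The Painter in Theorem 3 combines multiplicative weights with a degree threshold; such a threshold was used for $\tilde r(3,t)$ in [3].

## 2. Three lemmas

In this section $V=[n]$ with $n\ge2$, $k\ge20$, and $\ell$ is any integer with $\ell\ge\max\{k,\log n\}$.

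We will use the standard estimate that a sum $Z$ of independent indicators satisfies
$$\Pr(Z\ge z)\le2^{-z}\qquad\text{whenever }z\ge6\,\mathbb EZ.\tag{1}$$

A random set $P\subseteq V$, or its distribution, is *$R$-spread* if $\Pr(S\subseteq P)\le R^{-|S|}$ for every $S\subseteq V$. Summing $\Pr(y\in P)\le 1/R$ over $y\in A$ shows that
$$\text{if $P$ is $R$-spread and always $\emptyset\ne P\subseteq A$, then }|A|\ge R.\tag{2}$$

**Lemma 4 (kernel).** Let $R\ge1$ and let $\mathcal F$ be a family of more than $R^k$ sets of size $k$. There is a set $T$ with $|T|<k$ such that, if $K$ is uniform among the members of $\mathcal F$ containing $T$, then $K\setminus T$ is $R$-spread.

*Proof.* Choose $T$ to maximise $R^{|T|}\,|\{K\in\mathcal F:T\subseteq K\}|$. The maximum is at least $|\mathcal F|>R^k$, so $|T|<k$. Comparing $T$ with $T\cup S$, for $S$ disjoint from $T$, gives the spread condition. ∎

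**Lemma 5 (localisation).** Let $\Pi$ be a graph on $V$ with at most $Q$ edges. There are sets $Y_v$, for $v\in V$, each of size at most $\sqrt{2Q}$, with the following property. If $h\ge1$ is an integer and a $k$-set $K$ has fewer than $\binom{h+1}2$ pairs outside $\Pi$, then $|K\setminus Y_v|\le h$ for some $v$.

*Proof.* Order $V$ by nondecreasing degree, and let $Y_v$ be the set of neighbours of $v$ that come after $v$. Every member of $Y_v$ has degree at least $|Y_v|$, so $|Y_v|^2\le2Q$.

List $K$ in this order as $v_1,\dots,v_k$, and suppose that $|K\setminus Y_{v_i}|\ge h+1$ for every $i$. Then $v_i$ has at least $h+1-i$ later non-neighbours in $K$. Summing over $i\le h$ gives at least $\binom{h+1}2$ pairs outside $\Pi$. ∎

The next lemma is the main tool. The objects $\tau,\mu,A_j$ in it may depend arbitrarily on the random arrays.

**Lemma 6 (spread families obey the first moment bound).** Let $b\ge1$, let $R=200b\ell^4$, and let $\Sigma$ be a set of at most three *types*. For each pair $e$ of vertices, let $(X_e(\sigma,\sigma'))_{\sigma,\sigma'\in\Sigma}$ be a symmetric random array whose entries lie in $[0,b]$ and have mean at most $1$. Assume that the arrays of different pairs are independent.

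With probability at least $1-2^{-\ell^2}$, the following holds simultaneously for

- all maps $\tau:V\to\Sigma$,
- all $1\le s\le k$ and all $R$-spread distributions $\mu$ on $s$-subsets of $V$, and
- all $A_1,\dots,A_4\subseteq V$ whose union contains every set in the support of $\mu$.

Some $P$ in the support of $\mu$ satisfies
$$\prod_{\{u,v\}\subseteq P}X_{uv}(\tau(u),\tau(v))\le\prod_{y\in P}\frac{m(y)}{10b},\qquad\text{where } m(y)=\min\{|A_j|:y\in A_j\}.\tag{3}$$

*Proof.* Put $r=40\ell^2$ and $R_0=br\ell$, so that $R=5\ell R_0$.

**Step 1: a weighting attached to each sequence.** Fix a sequence $y_1,\dots,y_t$ of distinct vertices, each given a type. Write $X_{uv}$ for the entry selected by the types of $u$ and $v$.

We build nonnegative weights $\nu(K)$ on sets of size at most $k$. Initially $\nu(\emptyset)=1$ and all other weights are zero. With $\hat\nu(S)=\sum_{K\supseteq S}\nu(K)$, we maintain
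$$\hat\nu(S)\le R_0^{-|S|}\qquad\text{for all }S\ne\emptyset.\tag{4}$$

At the start of stage $i$, the weights are supported on subsets of $\{y_1,\dots,y_{i-1}\}$. Put
$$W_i=\sum_K\nu(K)\prod_{u\in K}X_{uy_i}.$$
If $W_i>8$, call position $i$ *bad* and do nothing. Otherwise, go through the sets $K\subseteq\{y_1,\dots,y_{i-1}\}$ with $|K|<k$, in lexicographic order of their index sets. For each, make $\nu(K\cup\{y_i\})$ as large as possible subject to (4) and
$$\nu(K\cup\{y_i\})\le\frac{\nu(K)}{8\ell i}\prod_{u\in K}X_{uy_i}.\tag{5}$$

Stage $i$ adds total weight at most $1/(\ell i)$. Since $1+\ln n\le\ell$, at all times
$$\sum_{K\ne\emptyset}\nu(K)\le1.\tag{6}$$

**Step 2: every sequence has few bad positions.** Condition on the arrays of the pairs inside $\{y_1,\dots,y_{i-1}\}$. This determines the first $i-1$ stages, and the variables $X_{uy_i}$ remain independent.

Expand $W_i^r$ as a sum over $r$-tuples. Since $\mathbb EX_{uy_i}^j\le b^{j-1}$ for $j\ge1$,
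$$\mathbb EW_i^r\le\sum_{K_1,\dots,K_r}\ \prod_{j=1}^r\nu(K_j)\,b^{|K_j\cap(K_1\cup\dots\cup K_{j-1})|}.$$
For any set $J$ with $|J|\le rk$, (4) and (6) give
$$\sum_K\nu(K)b^{|K\cap J|}\le\sum_{S\subseteq J}b^{|S|}\hat\nu(S)\le1+(1+b/R_0)^{rk}\le1+e<4.$$
Summing over $K_r,K_{r-1},\dots,K_1$ in turn yields $\mathbb EW_i^r\le4^r$. By Markov's inequality, position $i$ is bad with conditional probability at most $2^{-r}$. Hence any $u$ specified positions are all bad with probability at most $2^{-ru}$.

Suppose that a sequence of length $t$ has $u>t/(4k)$ bad positions. Then $u\ge1$ and $t<4ku$. The number of typed sequences of length less than $4ku$, with a marked set of positions, is at most $(6n)^{4ku}\le2^{5\ell^2u}$. Therefore, outside an event of probability at most
$$\sum_{u\ge1}2^{(5\ell^2-r)u}\le2^{-\ell^2},$$
every typed sequence of every length $t$ has at most $t/(4k)$ bad positions. Assume this from now on.

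**Step 3: choosing the sequence.** Let $\tau,\mu,A_1,\dots,A_4$ be given. Draw $P$ from $\mu$ and put $\rho(y)=\Pr(y\in P)$. List $V$ as $y_1,\dots,y_n$ in nonincreasing order of $\rho$, and run Step 1 with the types $\tau$. Since $\sum_y\rho(y)=s\le\ell$, we have $i\,\rho(y_i)\le\ell$. We exclude three events.

*(i) $P$ contains a vertex in a bad position.* For every $t$, at most $t/(4k)$ of the first $t$ positions are bad. Summation by parts gives
$$\sum_{i\text{ bad}}\rho(y_i)\le\frac1{4k}\sum_i\rho(y_i)\le\frac14 .$$

*(ii) $P$ contains a saturated set.* A nonempty set $S$ is *saturated* if (4) is an equality at the end of the construction. By spreadness and (6), this event has probability at most
$$\sum_{S\text{ saturated}}R^{-|S|}\le\sum_{S\neq\emptyset}(5\ell)^{-|S|}\hat\nu(S)\le\sum_{K\ne\emptyset}\nu(K)\Bigl[\bigl(1+\tfrac1{5\ell}\bigr)^k-1\Bigr]\le e^{1/5}-1<\frac14.$$

*(iii) For some $j$, $P$ contains a vertex $y\in A_j$ with $\rho(y)<1/(10|A_j|)$.* This has probability at most $4/10$.

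These probabilities sum to less than $1$, so some $P$ in the support avoids all three events. By (i) and (ii), each nonempty initial segment of $P$ received the full weight allowed by (5). Thus
$$\prod_{\{u,v\}\subseteq P}X_{uv}\ \prod_{y_i\in P}\frac1{8\ell i}=\nu(P)\le R_0^{-s}.$$
By (iii), each $y_i\in P$ has $i\le\ell/\rho(y_i)\le10\ell\,m(y_i)$. Hence
$$\frac{8\ell i}{R_0}\le\frac{2m(y_i)}{b\ell}\le\frac{m(y_i)}{10b},$$
which proves (3). ∎

## 3. Proof of Theorem 1

We first prove the geometric obstruction, which does not refer to any algorithm.

**Proposition 7.** Let $n,k,\ell$ be as in Section 2 and let $N\ge\sqrt n$. Put $q=(nN)^{-1/k}$ and $R=200\ell^4/q$. With probability at least $1-2^{1-\ell^2}$, the graph $G'\sim G(n,q)$ has the following property: for every $Y\subseteq V$ with $|Y|\le N$, at most $R^k$ of its $k$-cliques $K$ satisfy $|K\setminus Y|\le k/3$.

*Proof.* Apply Lemma 6 with one type, $b=1/q$ and $X_e=\mathbf 1[e\in G']/q$. Let $\Gamma(T)$ denote the common neighbourhood of $T$ in $G'$. By (1), outside an event of probability at most $n^k2^{-2\ell^2}\le2^{-\ell^2}$,
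$$|\Gamma(T)|\le\max\{6nq^{|T|},\,2\ell^2\}\qquad\text{for all }T\text{ with }|T|<k.$$
Assume this bound and the conclusion of Lemma 6.

Suppose that some $Y$ has more than $R^k$ such cliques. Lemma 4 gives a kernel $T$ and an $R$-spread random clique $P\subseteq\Gamma(T)$ of size $s=k-|T|\ge1$, always with $|P\setminus Y|\le k/3$. By (2), $|\Gamma(T)|\ge R>2\ell^2$. Therefore
$$|\Gamma(T)|\le m:=6nq^{k-s}.$$

Apply (3) with the sets $\Gamma(T)$ and $Y$. For some $P$ in the support,
$$q^{-s(s+1)/2}\le\prod_{y\in P}\frac{m(y)}{10},\tag{7}$$
where $m(y)\le m$ for all $y\in P$, and $m(y)\le\min\{m,N\}$ for $y\in P\cap Y$.

If $s\ge2k/3$, then at least half of $P$ lies in $Y$. The right side of (7) is then at most $(mN/100)^{s/2}$, so
$$1\le mNq^{s+1}/100=0.06\,nNq^{k+1}=0.06\,q.$$

If $s<2k/3$, we use only $m(y)\le m$ and obtain
$$1\le mq^{(s+1)/2}/10\le0.6\,nq^{k-s/2}\le0.6\,nq^{2k/3}=0.6\,(n/N^2)^{1/3}\le 0.6 .$$

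Both cases are impossible. ∎

*Proof of Theorem 1.* We may assume that $\Delta\le1$, and that the algorithm is deterministic and never repeats a query. We may also assume $n\le2Q$. Indeed, the algorithm touches at most $2Q$ vertices, which can be renamed in order of first appearance. This only decreases $\Delta$, and we keep the original value of $\ell$.

Put $N=\sqrt{2Q}$, take $q$ and $R$ from Proposition 7, and let $\theta=p/q=\Delta^{1/k}\le1$. Generate the input as follows. Sample $G'\sim G(n,q)$ and independent Bernoulli$(\theta)$ variables $\xi_e$, and let
$$G=\{e\in G':\xi_e=1\}.$$
Then $G\sim G(n,p)$. Condition on a graph $G'$ having the property in Proposition 7.

Let $M=\lceil k^2/20\rceil$ and $h=\lfloor k/3\rfloor$. Since $k\ge20$,
$$M<\frac{k^2}{20}+1\le\frac{(k-2)(k+1)}{18}\le\binom{h+1}2 .$$
Let $\mathcal K_t$ be the family of $k$-cliques of $G'$ having exactly $M$ unqueried pairs after $t$ queries. Apply Lemma 5 to the graph of queried pairs, and then Proposition 7 to each set $Y_v$. This gives $|\mathcal K_t|\le nR^k$.

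If the algorithm exposes a $k$-clique $K$ of $G$, then $K\in\mathcal K_t$ for some $t<Q$, and $\xi_e=1$ for each of the $M$ pairs of $K$ unqueried at that time. The family $\mathcal K_t$ is determined by $G'$ and the variables $\xi_e$ of the first $t$ queried pairs. Given these, the remaining variables are still independent Bernoulli$(\theta)$. So the conditional probability of success is at most
$$Q\,nR^k\theta^M\le Qn^2N\,(200\ell^4)^k\Delta^{k/20}.$$
Finally, $Qn^2N\le(nN)^3\le p^{-3k}$, because $\Delta\le1$. ∎

## 4. Proof of Corollary 2

The matching algorithm is greedy search followed by exhaustive search, as in [3, 6]. We include its analysis to obtain the stated error terms.

**Lemma 8.** Let $a\ge0$ and $s\ge1$ be integers, and put $N=\lceil10s^2p^{-(s-1)/2}\rceil$. One can expose a clique of size $a+s$ with probability at least $0.8$, using at most $10(a+N)p^{-a}$ vertices and at most $10a(a+N)p^{-a}+N^2$ queries.

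*Proof.* By testing fresh vertices, build an $a$-clique greedily and then find $N$ common neighbours of it. Each tested vertex costs at most $a$ queries, and the expected number tested is at most $(a+N)p^{-a}$. Stop if ten times this number does not suffice; this has probability at most $0.1$.

Now query all pairs among the $N$ common neighbours, and let $Z$ count the $s$-cliques there. Two independent uniform $s$-subsets share $j$ vertices with probability at most $(s^2/N)^j$. Hence
$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\le\sum_{j=0}^s(s^2/N)^jp^{-\binom j2}\le\sum_{j\ge0}10^{-j}=\frac{10}9,$$
and $\Pr(Z>0)\ge0.9$. ∎

**(a)** Write $L=\log n$ and take $k=\lceil(1+\delta/2)L+100\log L\rceil$. An algorithm that outputs a $k$-clique can expose it with $\binom k2\le n^\delta$ further queries. Theorem 1 then applies with $\ell=O(L)$ and $\Delta\le2L^{-100}$, and the success probability tends to zero.

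Conversely, apply Lemma 8 with
$$s=\lfloor\delta L-6\log L\rfloor,\qquad a=\max\{0,\lfloor(1-\delta/2)L-\log L\rfloor\}.$$
Then $N=O(n^{\delta/2}/L)$, and the algorithm uses $O(n/L)$ vertices and $O(n^\delta/L)$ queries.

**(b)** For the upper bound, use Lemma 8 with $a=\lfloor k/3\rfloor$ and $s=k-a$. Both $s-1$ and $a+(s-1)/2$ are at most $2k/3$.

For the lower bound we prove that
$$Q\le(p/k)^{100}p^{-2k/3}\ \text{ queries expose a $k$-clique with probability less than }1/10.\tag{8}$$
We may assume $Q\ge1$, which forces $k\ge20$. Take $n=2Q$. Then $\ell\le k/p$ and $\Delta\le3(p/k)^{150}$, so
$$200\ell^4p^{-3}\Delta^{1/20}\le212\,k^{-3.5}<1/100.$$
Theorem 1 gives (8).

**(c)** For the lower bound, take $p=1/2$ and apply (8) to each colour. For the upper bound, one colour has probability at least $1/2$ whatever $p$ is, and Builder applies (b) to that colour.

**(d)** Take $p=3m(\ln t)/t$ and $Q=\lfloor(p/m)^{100}p^{-2m/3}\rfloor$. The first $Q$ rounds take place within a randomly coloured complete graph on $2Q\le t^m$ vertices. This graph contains a blue $K_t$ with probability at most $t^{mt}e^{-p\binom t2}=o(1)$. Together with (8), this gives $\tilde r_{\rm rand}(m,t)\ge t^{2m/3-100-o(1)}$.

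Conversely, apply (b). If $p\ge1/t$, Builder obtains a red $K_m$ in $O(m^4t^{2m/3})$ rounds. If $p<1/t$, Builder obtains a blue $K_t$ in $O(t^4)$ rounds. ∎

## 5. Proof of Theorem 3

Against a random Painter, Builder wins by building a large monochromatic clique and then drawing all pairs in its common neighbourhood of that colour. Our Painter detects such neighbourhoods and biases the edges inside them towards the other colour.

Fix a small constant $\varepsilon>0$ and let $k$ be large. In this section, $o(1)$ denotes a quantity that tends to zero, uniformly in everything else, when first $k\to\infty$ and then $\varepsilon\to0$. We write $z^+=\max\{z,0\}$. Set
$$Q=\lfloor2^{0.7k}\rfloor,\quad n=2Q,\quad D=\lceil2^{0.29k}\rceil,\quad H=2Q/D,\quad a=\lceil0.29k\rceil,\quad \eta=2^{-2/\varepsilon}.$$

We describe a randomised Painter who survives $Q$ rounds with positive probability against any fixed strategy of Builder. This proves the theorem.

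### 5.1 The strategy

Painter names the vertices by elements of $V=[n]$, in order of first appearance. For each pair $e$ she privately samples a uniform label $U_e\in[0,1]$, a *red coin* and a *blue coin*. Each coin is *on* with probability $\eta$. All these choices are independent.

For each $a$-set $A\subseteq V$, define its red and blue *cells* by
$$C_{\rm red}(A)=\{y\notin A:U_{uy}\le\tfrac12\ \ \forall u\in A\},\qquad C_{\rm blue}(A)=\{y\notin A:U_{uy}>\tfrac12\ \ \forall u\in A\}.$$
Painter keeps weights $w_{\rm red}(A)$ and $w_{\rm blue}(A)$, all initially $1/\binom na$.

**Flags and types.** A vertex becomes *heavy* once its $D$-th edge has been coloured. At most $H$ vertices become heavy in $Q$ rounds. Newly heavy vertices are processed one at a time. For such a vertex $y$, and for each colour $c$, Painter does the following.

- If $\sum_{A:\,y\in C_c(A)}w_c(A)>D/H$, she declares $y$ to be *$c$-flagged*.
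- Otherwise, she multiplies $w_c(A)$ by $1+1/D$ for every $A$ with $y\in C_c(A)$.

The vertex $y$ then receives a permanent type. Its type is $-$ if it is only red-flagged, $+$ if it is only blue-flagged, and $0$ otherwise.

**Colouring.** Put $p_{--}=0.465$, $p_{++}=0.535$, and $p_{\sigma\sigma'}=1/2$ for all other pairs of types.

An edge is *early* if at least one endpoint is not yet heavy when the edge is drawn. An early edge has threshold $1/2$. Any other edge has threshold $p_{\sigma\sigma'}$, where $\sigma$ and $\sigma'$ are the types of its endpoints.

If neither coin of a drawn edge $e$ is on, Painter colours $e$ red exactly when $U_e$ is at most its threshold. Otherwise she chooses uniformly among the colours whose coins are on.

The strategy is symmetric in the two colours. It therefore suffices to show that the probability of a red $K_k$ tends to zero as $k\to\infty$.

**Lemma 9.** The following hold throughout the first $Q$ rounds.

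(i) Each red cell contains at most $k^2D$ heavy vertices that are not red-flagged.

(ii) Each $S\subseteq V$ contains at most $(2H/D)\max_A|S\cap C_{\rm blue}(A)|$ blue-flagged vertices.

*Proof.* Each update increases the total weight of its colour by at most $1/H$. So the total weight of each colour is always at most $2$.

If $C_{\rm red}(A)$ contains $j$ heavy vertices that are not red-flagged, then
$$2^{j/D}\le(1+1/D)^j\le2\binom na\le2^{k^2}.$$
This proves (i).

Weights never decrease, so every blue-flagged vertex $y$ still satisfies $\sum_{A:\,y\in C_{\rm blue}(A)}w_{\rm blue}(A)>D/H$. Summing over the blue-flagged $y\in S$ proves (ii). ∎

### 5.2 A good event

Let $G^0$ be the graph of pairs with $U_e\le1/2$. Let $G^+$ be the graph of pairs that have $U_e\le0.535$ or whose red coin is on. Every red edge belongs to $G^+$. For small $\varepsilon$, the edge probability of $G^+$ is at most $0.535+\eta\le2^{-0.9}$. Write $\Gamma^0(T)$ and $\Gamma^+(T)$ for common neighbourhoods in these two graphs.

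Let $\mathcal E$ be the event that the following three statements hold. It depends only on the labels and the red coins.

**(E1)** Every $k$-set contains at most $\varepsilon k^2$ pairs whose red coin is on.

**(E2)** For all $T$ with $|T|<k$ and all $a$-sets $A$,
$$\begin{aligned}|\Gamma^0(T)|&\le6n2^{-|T|}+3k^2,\\ |\Gamma^+(T)|&\le6n2^{-0.9|T|}+3k^2,\\ |\Gamma^+(T)\cap C_{\rm blue}(A)|&\le6n2^{-0.9|T|-a}+3k^2.\end{aligned}$$

**(E3)** The conclusion of Lemma 6 holds with $\ell=k$, $b=3$, $R=600k^4$, $\Sigma=\{-,0,+\}$ and
$$X_e(\sigma,\sigma')=\varepsilon+(1-\varepsilon)\,\frac{\mathbf 1[U_e\le p_{\sigma\sigma'}]}{p_{\sigma\sigma'}}.$$

We have $\Pr(\mathcal E)\to1$ as $k\to\infty$. Statement (E1) fails with probability at most $n^k2^{k^2/2}\eta^{\varepsilon k^2}\le2^{-k^2/2}$, and (E3) follows from Lemma 6. Statement (E2) follows from (1) and a union bound over at most $2^{2k^2}$ pairs $(T,A)$. An overlap between $T$ and $A$ causes no problem, because
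$$\Pr(e\in G^+,\ U_e>\tfrac12)=\Pr(e\in G^+)-\tfrac12\le\tfrac12\Pr(e\in G^+).$$

### 5.3 There are few possible completions

Let $M=\lfloor\varepsilon k^2\rfloor$. At a given time, a *candidate* is a $k$-clique of $G^+$ that has exactly $M$ undrawn pairs and whose drawn pairs are all red.

**Proposition 10.** Let $\varepsilon$ be sufficiently small and $k$ sufficiently large. On $\mathcal E$, at every time $t\le Q$ there are at most $(n+1)^{1+1/\varepsilon}R^k$ candidates.

*Proof.* Fix the time and the position of the game.

**Step 1: finding a spread family.** By Lemma 5, each candidate $K$ satisfies $|K\setminus Y|\le\lceil\sqrt{2\varepsilon}\,k\rceil$ for one of $n$ sets $Y$, each of size at most $\sqrt{2Q}$.

Orient each early edge away from an endpoint that was not heavy when the edge was drawn. All out-degrees are at most $D$. Given a candidate $K$, start with $Z=\emptyset$. While some $v\in K$ has more than $\varepsilon k$ out-neighbours in $K\setminus Z$, add all out-neighbours of $v$ in $V$ to $Z$. This stops within $1/\varepsilon$ steps. At the end, $|Z|\le D/\varepsilon$, and $K\setminus Z$ spans at most $\varepsilon k^2$ early edges.

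There are at most $(n+1)^{1+1/\varepsilon}$ possible pairs $(Y,Z)$. Suppose, for a contradiction, that more than $R^k$ candidates share one such pair. Lemma 4 gives a kernel $T$ and an $R$-spread random set $P=K\setminus T$, where $K$ ranges over those of these candidates that contain $T$. Write $|P|=xk$.

We have $P\subseteq\Gamma^+(T)$. If $x\le0.2$, then (E2) gives $|\Gamma^+(T)|\le12\cdot2^{-0.02k}+3k^2<R$, contradicting (2). Hence $0.2<x\le1$.

**Step 2: exceptional pairs and vertices.** Define $\tau:V\to\{-,0,+\}$ as follows. Put $\tau(y)=+$ if $y$ has type $+$. Put $\tau(y)=-$ if $y$ has type $-$ and $y\notin Z$. Put $\tau(y)=0$ in all other cases, including when $y$ is not heavy.

Call a pair of $K$ *irregular* if it is undrawn, or its red coin is on, or it is an early edge inside $K\setminus Z$. There are at most $3\varepsilon k^2$ irregular pairs. Every other pair $uv$ of $K$ satisfies
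$$U_{uv}\le p_{\tau(u)\tau(v)}.\tag{9}$$
Indeed, such a pair is red and its red coin is off, so its label is at most its threshold. That threshold exceeds $1/2$ only if both endpoints have type $+$. If $\tau(u)=\tau(v)=-$, the edge lies inside $K\setminus Z$ and so is not early; its threshold was therefore $p_{--}$.

Call $y\in K$ *stray* if at least one of the following holds:

- $y\notin Y$;
- $y$ lies in more than $\sqrt\varepsilon\,k$ irregular pairs of $K$;
- $y$ is not heavy and $y\notin Z$.

Each kind accounts for $O(\sqrt\varepsilon\,k)$ vertices. For the third kind, this is because every pair of such vertices is irregular.

**Step 3: small sets containing the other vertices.** We define sets $A_+,A_-,A_0$, not depending on $K$, such that each non-stray $y\in P$ lies in $A_{\tau(y)}$. Their sizes will satisfy $|A_\sigma|\le2^{(m_\sigma+o(1))k}$, where
$$\begin{aligned}m_+&=\min\{0.35,\ (0.9x-0.2)^+,\ 0.12+(0.9x-0.49)^+\},\\ m_-&=\min\{0.35,\ (x-0.3)^+\},\\ m_0&=\begin{cases}\min\{m_-,\,0.29\}&\text{if }x\le0.705,\\ m_-&\text{if }x>0.705.\end{cases}\end{aligned}$$

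Let $A_+$ be the set of blue-flagged vertices in $Y\cap\Gamma^+(T)$. The first term of $m_+$ comes from $|Y|\le\sqrt{2Q}$, and the second from (E2). The third comes from (E2) and Lemma 9(ii), since $H/D\le2^{0.12k+1}$.

Let $\mathcal T$ be the family of sets $T'\subseteq T$ with $|T\setminus T'|\le\sqrt\varepsilon\,k$, so that $|\mathcal T|=2^{o(1)k}$. Put
$$A_-=Y\cap\bigcup_{T'\in\mathcal T}\Gamma^0(T').$$
By (9), this set contains every non-stray $y\in P$ with $\tau(y)\ne+$. Its size bound follows from $|Y|\le\sqrt{2Q}$ and (E2).

If $x>0.705$, put $A_0=A_-$. Now suppose that $x\le0.705$. A non-stray $y\in P$ with $\tau(y)=0$ either lies in $Z$ or is heavy of type $0$. In the latter case, it is not red-flagged or it is blue-flagged. We may therefore take
$$A_0=A_-\cap\bigl(Z\ \cup\ \{\text{heavy vertices that are not red-flagged}\}\ \cup\ A_+\bigr).$$
Each $T'\in\mathcal T$ has $|T'|\ge(0.295-\sqrt\varepsilon)k\ge a$, so $\Gamma^0(T')$ lies in a red cell. By Lemma 9(i), and since $m_+\le0.2645$ in this range,
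$$|A_0|\le D/\varepsilon+|\mathcal T|k^2D+|A_+|\le2^{(0.29+o(1))k}.$$

**Step 4: applying Lemma 6.** Use (E3) with $\tau$ and the four sets $A_+,A_-,A_0,V$. Let $P$ satisfy (3), and let $x_\sigma k$ be the number of its vertices with $\tau=\sigma$. Thus $x_++x_-+x_0=x$.

On the left side of (3), an irregular pair contributes a factor of at least $\varepsilon$. By (9), every other pair contributes at least $(1-\varepsilon)/p_{\tau(u)\tau(v)}$. Note that $\log(1/0.465)>1.1$ and $\log(1/0.535)>0.9$. On the right side, each of the $o(1)k$ stray vertices contributes at most $n\le2^k$.

Taking logarithms and dividing by $k^2$ gives
$$\frac{x^2}2+\frac{x_-^2}{20}-\frac{x_+^2}{20}\le x_+m_++x_-m_-+x_0m_0+o(1).$$
Put $g=m_++x/20$. Since $x_+\le x$, we obtain
$$\Phi:=x_+g+x_0m_0+x_-m_--\frac{x_-^2}{20}-\frac{x^2}2\ \ge\ -o(1).\tag{10}$$

**Step 5: the contradiction.** We show that $\Phi\le-0.0005$. The three terms in $m_+$ give
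$$g\le\begin{cases}\max\{0.05x,\ 0.95x-0.2\}&\text{for }0.2\le x\le0.4,\\ \max\{0.12+0.05x,\ 0.95x-0.37\}&\text{for }0.4\le x\le0.8,\\ 0.35+0.05x&\text{for }0.8\le x\le1.\end{cases}$$
In particular, $g\le x/2-0.01$ throughout.

If $x\le0.59$ or $x\ge0.705$, then $m_0\le m_-\le x/2-0.0025$. Hence $\Phi\le-0.0025x\le-0.0005$.

For the remaining range, note that whenever $g\le c$ and $m_0\le c$,
$$\Phi\le cx-\frac{x^2}2+x_-(m_--c)-\frac{x_-^2}{20}\le cx-\frac{x^2}2+5(m_--c)^2.\tag{11}$$

- For $0.59\le x\le0.65$, take $c=0.29$; here $m_-=x-0.3$. The last expression in (11) is convex in $x$. Its values at the two endpoints are $-0.00295$ and $-0.00475$.
- For $0.65\le x\le0.705$, we have $g\le0.29975$, so take $c=0.3$; here $m_-=0.35$. Then $\Phi\le0.3x-x^2/2+0.0125\le-0.00375$.

This contradicts (10) when $\varepsilon$ is small and $k$ is large. ∎

### 5.4 Completing the proof

Fix $\varepsilon$ as in Proposition 10. Condition on labels and red coins for which $\mathcal E$ holds. The blue coin of a pair is not consulted before that pair is drawn. So, whatever has happened so far, each newly drawn edge is blue with conditional probability at least $\eta/2$.

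It follows that a candidate at time $t$ later becomes a red clique with conditional probability at most $(1-\eta/2)^M$. Every red $K_k$ was a candidate at some time $t<Q$. The conditional probability of a red $K_k$ is therefore at most
$$Q\,(n+1)^{1+1/\varepsilon}(600k^4)^k\,(1-\eta/2)^{\lfloor\varepsilon k^2\rfloor}=2^{O_\varepsilon(k\log k)-\Omega_\varepsilon(k^2)}\longrightarrow0 .$$
Since $\Pr(\mathcal E)\to1$, the probability of a red $K_k$ tends to zero. By symmetry the same holds for blue. Hence $\tilde r(k,k)\ge Q+1>2^{0.7k}$. ∎

## 6. The lower-order term in $f(K_k,p)$

Conjecture 9 of [3] makes the finer prediction $f(K_k,p)=2^{o(k)}p^{-2k/3+c_k}$, for explicit bounded constants $c_k$. Corollary 2(b) proves this whenever $\log(1/p)=o(k)$. For all $p$, it proves it up to an additive constant in the exponent of $p$.

Read as a statement about fixed $k$ and $p\to0$, however, the prediction is false. It has $c_8=8/15$, and so gives the exponent $24/5$ for $K_8$. A variant of the construction in [3] does better.

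**Proposition 11.** As $p\to0$, $f(K_8,p)=O(p^{-19/4})$.

*Proof.* Find an edge, and then find disjoint sets $A$ and $W$ of common neighbours of its endpoints, with $|A|=\lceil p^{-5/4}\rceil$ and $|W|=\lceil10p^{-11/4}\rceil$. Query all pairs between $A$ and $W$. Then query every pair in $W$ that has a common neighbour in $A$. The expected number of queries is
$$O\bigl(|W|p^{-2}+|A||W|+|A||W|^2p^2\bigr)=O(p^{-19/4}).$$

Let $Z$ count the 6-cliques with one vertex in $A$ and five in $W$. Each is exposed, and forms a $K_8$ together with the initial edge. We have $\mathbb EZ\to10^5/120$.

The nonempty intersection of two distinct such sets consists either of $j$ vertices of $W$ with $1\le j\le5$, or of one vertex of $A$ and $j\le4$ vertices of $W$. The expected numbers of cliques of these shapes are
$$\Theta\bigl(p^{-11j/4+\binom j2}\bigr)\quad\text{and}\quad\Theta\bigl(p^{-5/4-7j/4+\binom j2}\bigr),$$
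and all of them tend to infinity. Each shape contributes to $\operatorname{Var}Z$ at most a constant times $(\mathbb EZ)^2$ divided by its expected count. Thus $\operatorname{Var}Z\le\mathbb EZ+o(1)$, and $\Pr(Z>0)>0.9$ for small $p$. Stopping after ten times the expected number of queries loses probability at most $0.1$. ∎

The exact exponent of $f(K_k,p)$ for general fixed $k$ remains open, as does the exponential growth rate of $\tilde r(k,k)$.
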